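\documentclass[10pt]{amsart}
\usepackage{amsmath,amsfonts,amssymb}

\def\C{\mathbb C}
\def\R{\mathbb R}
\def\Z{\mathbb Z}
\def\CP{\mathbb P}
\def\om{\overline{\mathcal M}}
\def\pt{\mathrm{pt}}
\def\ev{\mathrm{ev}}
\def\vir{\mathrm{vir}}
\def\Deg{\mathrm{Deg}}
\def\la{\langle}
\def\ra{\rangle}
\def\n{\noindent}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}

\begin{document}

\title{Virtual localization and strong uniruledness of Hamiltonian $S^1$-manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that a closed symplectic manifold with a nontrivial Hamiltonian circle action is strongly uniruled, by spheres of area at most the oscillation of the moment map. The same number bounds its Gromov width.
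\end{abstract}

\maketitle

A closed symplectic manifold $(X^{2n},\omega)$ is {\em uniruled} if it has a nonzero genus zero Gromov-Witten invariant $\la\pt,a_2,\ldots,a_k\ra_\beta$ with $\beta\ne0$. It is {\em strongly uniruled} if one can take $k=3$. The strong form is the one seen by the small quantum product. For projective manifolds, both conditions say that $X$ is covered by rational curves, by work of Koll\'ar and Ruan (see \cite[\S3.1]{LR}). For symplectic manifolds it is not known whether they agree. Hu-Li-Ruan (\cite{HLR}) proved that uniruledness is invariant under blow-up and blow-down, and left the same question open for the strong form.

A projective manifold with a nontrivial $\C^*$-action is covered by rational curves, namely the orbit closures. The symplectic analogue is McDuff's theorem that every Hamiltonian $S^1$-manifold is uniruled (\cite{M}). Her proof works on a blow-up and then returns to $X$ by \cite{HLR}, and the last step gives no control of the number of constraints. She obtained the strong form only under extra hypotheses, for instance for semifree actions. To our knowledge, the question whether every Hamiltonian $S^1$-manifold is strongly uniruled has remained open.

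In this paper we answer it affirmatively, with two constraints and with sharp bounds. Let $H$ be the moment map of a nontrivial action of $\R/\Z$. We find $\beta\in H_2(X;\Z)$ and $a\in H^*(X)$ such that
$$
\la\pt,a\ra_\beta\ne0,\qquad 0<\omega(\beta)\le\max H-\min H,\qquad 2\le c_1(\beta)\le n+1
$$
(Theorem \ref{main}). Nothing is assumed about the weights, the fixed set or the first Chern class.

It follows that the Gromov width of $X$ is at most $\max H-\min H$. For the rotation of $S^2\times M$ this is the non-squeezing theorem. The bound was known for semifree actions with an isolated maximum on monotone manifolds (\cite{HwS}). For toric manifolds it was conjectured in \cite{AHN} and proved in \cite{BC} by algebraic geometry. We also show that on a monotone Hamiltonian $S^1$-manifold, quantum multiplication by $c_1$ has at least two distinct eigenvalues.

The proof has two ingredients. The first is the symplectic virtual localization formula of Chen-Li (\cite{CL}, see also \cite{Hi}). We apply it to Seidel's fibration over $\CP^1$ (\cite{S}, \cite{MT}), with a high power of a cotangent class inserted. This kills the contribution of every fixed locus except that of one regular section, and that contribution produces a pole in the equivariant parameter. The second is the topological recursion relation. It shows that such a pole can only come from two-point invariants of $X$.

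The identity that we obtain, Theorem \ref{identity}, can be read as the leading term of one entry of the intertwining relation for shift operators. For projective manifolds that relation is due to Okounkov-Pandharipande, Braverman-Maulik-Okounkov and Iritani (see \cite[\S3]{I}), and Cai (\cite{Ca}) carried shift operators over to symplectic manifolds. Playing poles against polynomiality goes back to Givental (\cite{Gi}). What is new here is the non-vanishing drawn from the identity. We prove the identity directly, without computing the virtual classes of the other fixed loci.

There are three parts. Part I lists the facts that we quote and constructs the fibration. Part II contains the localization. Part III proves the main theorem and its consequences, and ends with an example.

\vskip 0.2in
\begin{center}{\bf Part I. Preliminary}\end{center}

\section{Gromov-Witten invariants}

\subsection{Basic properties}
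Manifolds are closed and connected, and all curves have genus zero. Cohomology has complex coefficients. Only classes of even degree will contribute, so $H^*$ denotes the even part.

Let $G=S^1=\R/\Z$. We write $H_G^*(\mathrm{point})=\C[z]$, where $z$ is the Euler class of the representation of weight one. Let $M$ be a Hamiltonian $G$-manifold with an invariant compatible almost complex structure. Then $H^*_G(M)$ is a free $\C[z]$-module with a perfect Poincar\'e pairing (\cite{Ki}). Let $\{e_i\}$ and $\{e^i\}$ be dual bases. The equivariant invariants are
$$
\la\tau_k a,b_1,\ldots,b_l\ra^M_\beta=\int_{[\om_{0,l+1}(M,\beta)]^\vir}\psi^k\,\ev_0^*a\prod_{j=1}^l\ev_j^*b_j,
$$
where $\psi$ is the equivariant Chern class of the cotangent line at the marked point carrying $a$. We use the construction of \cite{HS} and \cite{Hi}, and the following standard properties (see \cite{Hi} and \cite[\S3]{Ca}).

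\begin{enumerate}
\item[(P1)] The invariants lie in $\C[z]$. They vanish unless $\beta$ is represented by a stable map, and only finitely many classes of bounded area are so represented.
\item[(P2)] (Divisor equation.) For $\beta\ne0$ and $D\in H^2_G(M)$,
$$
\la\tau_ka,b_1,\ldots,b_l,D\ra_\beta=(D\cdot\beta)\la\tau_ka,b_1,\ldots,b_l\ra_\beta+\la\tau_{k-1}(aD),b_1,\ldots,b_l\ra_\beta.
$$
The last term is omitted if $k=0$.
\item[(P3)] (Topological recursion.) With $\la e^i,b,c\ra_0=\int_Me^ibc$,
$$
\la\tau_{k+1}a,b,c\ra_\beta=\sum_{\beta_1+\beta_2=\beta,\ \beta_1\ne0}\ \sum_i\la\tau_ka,e_i\ra_{\beta_1}\la e^i,b,c\ra_{\beta_2}.
$$
\end{enumerate}
The ordinary invariants have the same properties. They do not depend on the almost complex structure, and they vanish unless the degrees of the insertions add up to the virtual dimension.

\subsection{The virtual localization formula}
\begin{theorem}[\cite{CL}; {\cite[Theorem 5.13]{Hi}}]\label{loc}
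The fixed locus of $G$ in $\om=\om_{0,l}(M,\beta)$ is a finite disjoint union of open and closed pieces $F$. Each piece has a virtual class and a virtual normal bundle $N_F$, given by the invariant part and the moving part of the deformation theory of stable maps. For every equivariant class $\gamma$,
$$
\int_{[\om]^\vir}\gamma=\sum_F\int_{[F]^\vir}\frac{\gamma|_F}{e_G(N_F)},\qquad \frac1{e_G(N_F)}\in H^*(F)[z,z^{-1}].
$$
\end{theorem}
The algebraic version is due to Graber-Pandharipande (\cite{GP}). Near a map with smooth domain, no automorphisms and surjective linearized operator, $\om$ is a manifold. There $[F]^\vir$ and $N_F$ are the ordinary fundamental class and normal bundle.

\subsection{Descendants of the point class}
Let $(X^{2n},\omega)$ be a symplectic manifold with $n\ge1$, and let $(\cdot,\cdot)$ be its Poincar\'e pairing. All invariants of $X$ below are the ordinary ones.

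We use series $\sum_{A\ge0}c_Aq^A$ with real exponents and finitely many terms below any bound. We write $o(q^L)$ for a series whose exponents are all greater than $L$. The small quantum product is
$$
(a*b,c)=\sum_\beta\la a,b,c\ra^X_\beta\,q^{\omega(\beta)}.
$$
Set $s_{-1}=\pt$, and define $H^*(X)$-valued series $s_k$, $k\ge0$, and $s(t)$ by
\begin{equation}\label{defs}
(s_k,a)=\sum_{\beta\ne0}\la\tau_k\pt,a\ra^X_\beta\,q^{\omega(\beta)},\qquad s(t)=\sum_{k\ge-1}t^{-k-1}s_k.
\end{equation}
If $a\in H^{2j}(X)$ and $\la\tau_k\pt,a\ra_\beta\neq0$, the dimension formula gives
\begin{equation}\label{dim}
c_1(\beta)=j+k+1.
\end{equation}
So each coefficient of $s(t)$, as a series in $q$, is a polynomial in $t^{-1}$. The next lemma is the usual quantum differential equation.

\begin{lemma}\label{qde}
$q\,\partial_q s_k=[\omega]*s_{k-1}$ for all $k\ge0$.
\end{lemma}
\n{\bf Proof. }Since $\pt\cup[\omega]=0$, (P2) gives
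$$
\la\tau_k\pt,a,[\omega]\ra_\beta=\omega(\beta)\la\tau_k\pt,a\ra_\beta .
$$
For $k=0$ this is the claim. For $k\ge1$, apply (P3) to the left side and sum over $\beta$. q.e.d.

\section{The fibration of a circle action}

\subsection{Construction}
From now on $X$ carries a nontrivial Hamiltonian circle action. Its generator $\xi$ satisfies $\iota_\xi\omega=-dH$. We add a constant to $H$ so that
$$
\min H=1,\qquad\max H=1+L.
$$
Fix an invariant compatible almost complex structure $J_X$ and a maximum point $x_0$ of $H$. The nonzero weights of $T_{x_0}X$ are negative, and there is at least one since the action is nontrivial. Denote them by $-w_1,\ldots,-w_r$, and put
$$
d=w_1+\cdots+w_r\ge1.
$$

Let $S^3\subset\C^2$ be the unit sphere. Let $R$ be the generator of the Hopf action of $\R/\Z$, and let $\alpha$ be the standard connection form, with $\alpha(R)=1$. Then $d\alpha$ is the pullback of an area form $\nu$ on $\CP^1$ of total area one. Define
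$$
\pi:E=(X\times S^3)/S^1\to\CP^1,
$$
where the circle acts with generator $(-\xi,R)$. The closed form $\omega+d(H\alpha)$ is invariant and is annihilated by $(-\xi,R)$. So it descends to a form $\Omega$ on $E$.

The connection $\alpha$ splits $TE$ into a vertical and a horizontal part. Let $J$ be $J_X$ on the first and the lift of the complex structure of $\CP^1$ on the second. By the {\em degree} of a class in $H_2(E;\Z)$ we mean its degree over $\CP^1$.

\begin{lemma}\label{area}
$\Omega$ is symplectic, $J$ is compatible with $\Omega$, and $\pi$ is holomorphic. Each fibre is a copy of $(X,\omega,J_X)$. Every stable map of degree one has area at least $1$.
\end{lemma}
\n{\bf Proof. }The two parts of $TE$ are $\Omega$-orthogonal. The form $\Omega$ equals $\omega$ on the vertical part and $H\pi^*\nu$ on the horizontal part. Since $H\ge1$, we have $\Omega(v,Jv)\ge\pi^*\nu(v,Jv)$ for all $v$. The claims follow. q.e.d.

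\subsection{Rotating the base}
Let $G$ act on $E$ by
$$
g\cdot[x,v_1,v_2]=[x,v_1,e^{2\pi ig}v_2].
$$
This action preserves $J$ and is Hamiltonian, with moment map $H|v_2|^2$. Put $\zeta=v_2/v_1$, and let $X_0$ and $X_\infty$ be the fibres over $\zeta=0$ and $\zeta=\infty$. Their normal bundles are trivial, of weights $1$ and $-1$. It is important that {\em $G$ acts trivially on $X_0$}.

Let $p_0=[x_0,1,0]\in X_0$. Let $p$ and $f$ be the equivariant Poincar\'e duals of $p_0$ and $X_\infty$ in $E$. Then
\begin{equation}\label{pf}
p|_{X_0}=z\cdot\pt,\qquad p|_{X_\infty}=0,\qquad pf=0,\qquad f^2=-zf.
\end{equation}
For $\beta\in H_2(E;\Z)$, the number $f\cdot\beta$ is the degree of $\beta$.

\subsection{The section through the maximum}
The fixed point $x_0$ defines a $G$-invariant holomorphic section
$$
u_0=(\{x_0\}\times S^3)/S^1,
$$
of area $H(x_0)=1+L$. Its vertical derivative vanishes. So the vertical linearized operator is the Dolbeault operator of the bundle associated to $T_{x_0}X$ (compare \cite{MT}). This bundle is
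\begin{equation}\label{normal}
\mathcal O(w_1)\oplus\cdots\oplus\mathcal O(w_r)\oplus\mathcal O^{\,n-r}.
\end{equation}
It has no $H^1$, so $u_0$ is regular.

\begin{lemma}\label{unique}
$u_0$ is the only $G$-invariant holomorphic section through $p_0$.
\end{lemma}
\n{\bf Proof. }Over $\zeta=\rho e^{i\theta}\in\C$, write a section as $[x(\zeta),v(\zeta)]$ with $v(\zeta)=(1,\zeta)/\sqrt{1+\rho^2}$. Invariance says that $x$ depends only on $\rho$. We have
$$
v^*\alpha=\frac{\rho^2\,d\theta}{2\pi(1+\rho^2)},
$$
and the vectors $(0,R)$ and $(\xi,0)$ have the same image in $TE$. Hence the vertical parts of the derivatives of the section along $\partial_\rho$ and $\partial_\theta$ are $x'(\rho)$ and $\rho^2\xi/2\pi(1+\rho^2)$. The Cauchy-Riemann equation becomes
$$
x'(\rho)=-\frac{\rho}{2\pi(1+\rho^2)}\,J_X\,\xi(x).
$$
This differential equation is regular at $\rho=0$. Since $x(0)=x_0$ and $\xi(x_0)=0$, its solution is constant. q.e.d.

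\vskip 0.2in
\begin{center}{\bf Part II. The localization}\end{center}

\section{Fixed loci and their contributions}

\subsection{Degree zero}
\begin{lemma}\label{vertical}
For $\gamma\in H_G^*(E)$ and $k\ge0$,
$$
\sum_{\beta\ne0,\ \deg\beta=0}\la\tau_kp,\gamma\ra^E_\beta\,q^{\Omega(\beta)}=(s_k,\gamma|_{X_0}).
$$
Here $\gamma|_{X_0}\in H^*(X)[z]$, and the pairing is extended linearly in $z$.
\end{lemma}
\n{\bf Proof. }Apply Theorem \ref{loc}. A stable map of degree zero lies in one fibre. If it is fixed, this fibre is $X_0$ or $X_\infty$. Maps to $X_\infty$ do not contribute, by \eqref{pf}.

Every map to $X_0$ is fixed, so these maps form moduli spaces $\om_{0,2}(X,\beta')$. Along them $TE$ splits as the sum of $TX$ and a trivial line of weight one. The invariant part of the deformation theory is therefore that of maps to $X$. The moving part is the line of constant normal fields, since the domain has genus zero. Its Euler class $z$ cancels the factor $z$ in $p|_{X_0}$. q.e.d.

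\subsection{Degree one}
A stable map of degree one has one component which is a section of $\pi$. All its other components are mapped into fibres. Let $u$ be such a map with one marked point $y$, and suppose that $u$ is fixed by $G$. Then a finite cover of $G$ acts on the marked domain and makes $u$ equivariant. Hence $u(y)$ lies in $X_0$ or $X_\infty$. If $u(y)\in X_0$, there are two cases.

\vskip 0.1in
\n{\em Type I: $y$ lies on a component mapped into $X_0$.} Since $G$ acts trivially on $X_0$, the group acts on this component by automorphisms of the map, fixing the special points. By stability there are only finitely many such automorphisms. So the action on this component is trivial, and the cotangent line at $y$ has weight $0$.

\vskip 0.1in
\n{\em Type II: $y$ lies on the section.} Then the section is $G$-invariant, $y$ is its point over $\zeta=0$, and the cotangent line at $y$ has weight $-1$.

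\vskip 0.1in
The weight is locally constant on the fixed locus. So we may assume that each piece $F$ with $\ev(F)\subset X_0$ has a single type.

\begin{prop}\label{large}
Let $\sigma\in H_2(E;\Z)$ have degree one and area at most $1+L$. For all sufficiently large $N$,
$$
\la\tau_Np\ra^E_\sigma=
\begin{cases}
\dfrac{(-z)^{N-d}}{w_1!\cdots w_r!}&\mbox{if }\sigma=[u_0],\\[2mm]
0&\mbox{otherwise.}
\end{cases}
$$
\end{prop}
\n{\bf Proof. }Apply Theorem \ref{loc} to $\psi^N\ev^*p$. Pieces with $\ev(F)\subset X_\infty$ contribute zero by \eqref{pf}. On a piece of type I, $\psi|_F$ is an ordinary class in $H^2(F)$. Such a piece contributes zero once $2N$ exceeds the dimension of $[F]^\vir$. There are finitely many pieces, so for large $N$ only type II remains.

Let $u$ be of type II with $u(y)=p_0$. By Lemma \ref{unique} its section is $u_0$, which already has area $1+L$. So $u$ has no other nonconstant component, and by stability it has no other component at all. Thus $u=u_0$ and $\sigma=[u_0]$.

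We have $p|_{X_0}=z\cdot\pt$, and we may take $\pt$ to be supported in an arbitrarily small neighbourhood of $p_0$. By compactness, the integrand on the pieces of type II then vanishes if $\sigma\ne[u_0]$. If $\sigma=[u_0]$, it is supported in a small neighbourhood of $u_0$.

Near $u_0$ the moduli space is a manifold. Its tangent space at $u_0$ is the sum of two parts. One is the line $T_0\CP^1$ of motions of $y$, which has weight $1$. The other is the space of holomorphic sections of \eqref{normal}. As $G$ acts trivially on the fibre over $\zeta=0$, the sections $1,\zeta,\ldots,\zeta^w$ of $\mathcal O(w)$ have weights $0,-1,\ldots,-w$.

Evaluation at $\zeta=0$ is a complex linear isomorphism from the subspace of weight zero to $T_{x_0}X$. So $\ev:F\to X_0$ is an orientation preserving local diffeomorphism at $u_0$. Moreover, at the point $u_0$,
$$
\psi=-z,\qquad e_G(N_F)=z\prod_{j=1}^r\prod_{m=1}^{w_j}(-mz)=z\,(-z)^d\,w_1!\cdots w_r!.
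$$
Since $\ev^*\pt$ has top degree on $F$ near $u_0$, the contribution is $(-z)^N\cdot z$ divided by this Euler class. q.e.d.

\section{The localization identity}

\subsection{A recursion}
Let $\sigma$ run over the classes of degree one, and let $\{e_i\}$, $\{e^i\}$ be dual bases of $H^*_G(E)$. Define
$$
I_k=\sum_\sigma\la\tau_kp\ra^E_\sigma\,q^{\Omega(\sigma)-1},\qquad
\mathbf S=\sum_\sigma\sum_i\la e^i\ra^E_\sigma\;e_i|_{X_0}\;q^{\Omega(\sigma)-1}.
$$
By Lemma \ref{area} all exponents are nonnegative. By (P1) the coefficients of $\mathbf S$ lie in $H^*(X)[z]$. This is all that we need to know about $\mathbf S$.

\begin{lemma}\label{rec}
$I_0=(\pt,\mathbf S)$, and $I_{k+1}=-zI_k+(s_k,\mathbf S)$ for $k\ge0$.
\end{lemma}
\n{\bf Proof. }We have $p=\sum_i(\int_Ep\,e_i)\,e^i$ and $\int_Ep\,e_i=(\pt,e_i|_{X_0})$. This gives the formula for $I_0$.

Since $f\cdot\sigma=1$ and $pf=0$, (P2) gives
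$$
\la\tau_{k+1}p,f,f\ra_\sigma=\la\tau_{k+1}p\ra_\sigma.
$$
Expand the left side by (P3), with $\sigma=\beta_1+\beta_2$. Stable maps have nonnegative degree, because $\pi$ is holomorphic. So there are three kinds of terms.

(a) $\beta_2=0$. By \eqref{pf} and (P2) we get
$$
\la\tau_kp,f^2\ra_\sigma=-z\la\tau_kp,f\ra_\sigma=-z\la\tau_kp\ra_\sigma.
$$

(b) $\beta_2$ is nonzero and of degree zero. Then $f\cdot\beta_2=0$, so $\la e^i,f,f\ra_{\beta_2}=0$ by (P2).

(c) $\beta_2$ has degree one, and $\beta_1$ is nonzero and of degree zero. Then $\la e^i,f,f\ra_{\beta_2}=\la e^i\ra_{\beta_2}$ by (P2).

Multiply by $q^{\Omega(\sigma)-1}$ and sum over $\sigma$. The terms (a) give $-zI_k$. By Lemma \ref{vertical}, the terms (c) give $(s_k,\mathbf S)$. q.e.d.

\subsection{The identity}
\begin{theorem}\label{identity}
The series $\mathbf S$ has nonnegative exponents and coefficients in $H^*(X)[z]$, and
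\begin{equation}\label{id}
\big(s(-z),\mathbf S\big)=\frac{q^L}{(-z)^d\,w_1!\cdots w_r!}+o(q^L).
\end{equation}
\end{theorem}
\n{\bf Proof. }By Lemma \ref{rec} and induction on $N$,
$$
(-z)^{-N}I_N=\sum_{k=-1}^{N-1}(-z)^{-k-1}(s_k,\mathbf S).
$$
By \eqref{dim} and (P1), $s_k=o(q^L)$ for all large $k$. So for large $N$ the right side is $(s(-z),\mathbf S)+o(q^L)$. Only finitely many classes $\sigma$ of area at most $1+L$ occur in $I_N$. Hence for large $N$ the left side is given, up to $o(q^L)$, by Proposition \ref{large}. q.e.d.

\vskip 0.2in
\begin{center}{\bf Part III. Strong uniruledness}\end{center}

\section{The main theorem}

\begin{theorem}\label{main}
Let $(X^{2n},\omega)$ be a closed connected symplectic manifold with a nontrivial Hamiltonian action of $\R/\Z$ and moment map $H$. Put $L=\max H-\min H$. Then $[\omega]*\pt$ has a nonzero term of exponent at most $L$. In particular, there are $\beta\in H_2(X;\Z)$ and $a\in H^*(X)$ with
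$$
\la\pt,a\ra^X_\beta\ne0,\qquad0<\omega(\beta)\le L,\qquad2\le c_1(\beta)\le n+1,
$$
and $X$ is strongly uniruled.
\end{theorem}
\n{\bf Proof. }Suppose that $[\omega]*\pt=o(q^L)$. For $k\ge0$ all exponents of $s_k$ are positive, and quantum multiplication does not lower exponents. So Lemma \ref{qde} shows, by induction, that $s_k=o(q^L)$ for every $k\ge0$. Hence
$$
\big(s(-z),\mathbf S\big)=(\pt,\mathbf S)+o(q^L).
$$
The coefficient of $q^L$ on the right is a polynomial in $z$. By \eqref{id} it is a nonzero multiple of $z^{-d}$, with $d\ge1$. This contradiction proves the first claim.

Since $[\omega]*\pt=q\,\partial_qs_0$, there are $\beta$ with $0<\omega(\beta)\le L$ and $a\in H^{2j}(X)$ such that $\la\pt,a\ra_\beta\ne0$. We have $j\le n$. We also have $j\geq1$, since $\la\pt,1\ra_\beta=0$ by the fundamental class axiom. So \eqref{dim} gives $2\le c_1(\beta)\le n+1$. Finally,
$$
\la\pt,a,[\omega]\ra_\beta=\omega(\beta)\la\pt,a\ra_\beta\ne0 .
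$$
q.e.d.

\begin{remark}\rm
The bounds are sharp. For the action on $\CP^n$ which rotates one homogeneous coordinate, $\beta$ is the class of a line, with $\omega(\beta)=L$ and $c_1(\beta)=n+1$. For the rotation of $S^2\times T^{2n-2}$ we have $\omega(\beta)=L$ and $c_1(\beta)=2$. Translations of a torus show that the theorem fails for non-Hamiltonian actions. We do not settle whether uniruledness implies strong uniruledness in the absence of a circle action.
\end{remark}

\section{Applications}

\subsection{Gromov width and Chern numbers}
The Gromov width $w_G(X)$ is the supremum of the numbers $\pi\rho^2$ such that the ball $B^{2n}(\rho)$ embeds symplectically in $X$.

\begin{corollary}\label{width}
Under the assumptions of Theorem \ref{main},
$$
w_G(X)\le\max H-\min H .
$$
If a nontrivial torus acts effectively and in a Hamiltonian way on $X$, then $w_G(X)$ is at most the lattice width of the moment polytope.
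\end{corollary}
\n{\bf Proof. }We use Gromov's argument (\cite{Gr}). Given an embedding of $B^{2n}(\rho)$ and $\rho'<\rho$, choose a compatible almost complex structure which is standard on $B^{2n}(\rho')$. Since $\la\pt,a\ra_\beta\ne0$, some stable map of class $\beta$ passes through the centre. So the centre lies on a nonconstant holomorphic sphere of area at most $L$. This sphere is not contained in the ball, where $\omega$ is exact. By the monotonicity theorem its area is at least $\pi\rho'^2$. Now let $\rho'\to\rho$.

The lattice width is the minimum of $\max H-\min H$ over the circle subgroups of the torus. This gives the second claim. q.e.d.

\begin{corollary}
The minimal Chern number of $X$, that is, the nonnegative generator of $c_1(\pi_2(X))$, lies between $1$ and $n+1$. If it equals $n+1$, then $\la\pt,\pt\ra_\beta\ne0$ for some $\beta$ with $\omega(\beta)\le L$.
\end{corollary}
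\n{\bf Proof. }The class $\beta$ of Theorem \ref{main} is spherical, so the minimal Chern number divides $c_1(\beta)$. If $c_1(\beta)=n+1$, then $a$ has top degree by \eqref{dim}. q.e.d.

\subsection{Monotone manifolds}
Suppose that $c_1(X)=[\omega]$. Then we may set $q=1$ in the quantum product. Let $\Deg$ act on $H^{2j}(X)$ as multiplication by $j$. We need the exponential type theorem, proved by Pomerleano-Seidel (\cite{PS}) under an extra hypothesis and by Z. Chen in general.

\begin{theorem}[\cite{Ch}]\label{exp}
Let $X$ be a closed monotone symplectic manifold. Over $\C((t))$, the connection
$$
\partial_t+t^{-1}(\Deg-n/2)+t^{-2}\,c_1*
$$
is a direct sum of connections of the form $(\partial_t+\lambda t^{-2})\otimes\nabla_\lambda$, where $\lambda$ is an eigenvalue of $c_1*$ and $\nabla_\lambda$ is regular singular.
\end{theorem}

\begin{theorem}
If a closed monotone symplectic manifold has a nontrivial Hamiltonian circle action, then $c_1*$ has at least two distinct eigenvalues. In particular it is not nilpotent, and the small quantum cohomology ring has a nontrivial idempotent.
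\end{theorem}
\n{\bf Proof. }Write $\bar s_k$ and $\bar s(t)$ for $s_k$ and $s(t)$ at $q=1$. By \eqref{dim},
\begin{equation}\label{homog}
s_k=q^{\,n+k+1-\Deg}\,\bar s_k,\qquad s(t)=q^{\,n-\Deg}\,\bar s(t/q).
\end{equation}
So Lemma \ref{qde} reads
$$
(n+k+1-\Deg)\,\bar s_k=c_1*\bar s_{k-1}.
$$
The eigenvalues of the operator on the left are at least $k+1$. Hence $\bar s(t)$ converges for all $t\ne0$, and it satisfies
$$
t\,\partial_t\bar s+(\Deg-n)\,\bar s+t^{-1}c_1*\bar s=0.
$$

Suppose that $c_1*$ has a single eigenvalue $\lambda$. Then $P(t)=e^{-\lambda/t}\bar s(t)$ solves the same equation with $c_1*$ replaced by $(c_1-\lambda)*$. By Theorem \ref{exp} this equation is regular singular at $t=0$. So its single-valued solution $P$ is meromorphic there. Being a power series in $t^{-1}$, $P$ is therefore a polynomial in $t^{-1}$. Let $C$ be its degree. By \eqref{homog},
$$
e^{\lambda q/z}s(-z)=q^{\,n-\Deg}P(-z/q)
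$$
has a pole of order at most $C$ at $z=0$.

Now run the circle action $m$ times faster. This replaces $L$, $w_j$, $d$ and $\mathbf S$ by $mL$, $mw_j$, $md$ and another series $\mathbf S_m$. It does not change $s$. Multiplying \eqref{id} by $e^{\lambda q/z}=1+o(q^0)$, we get
$$
\big(e^{\lambda q/z}s(-z),\mathbf S_m\big)=\frac{q^{mL}}{(-z)^{md}\prod_j(mw_j)!}+o(q^{mL}).
$$
The coefficients of $\mathbf S_m$ are polynomials in $z$. So every coefficient on the left has a pole of order at most $C$. This is impossible when $md>C$.

Finally, the projection to a generalized eigenspace of $c_1*$ is a polynomial in $c_1*$. It is thus multiplication by an idempotent, which is neither $0$ nor $1$. q.e.d.

\subsection{An example}
We check \eqref{id} in a case where the moduli spaces are obstructed. Let $X=\CP^1$ have area one, and let the circle rotate it twice. Then $L=d=w_1=2$, and $E$ is the second Hirzebruch surface. From $\pt*\pt=q$ and Lemma \ref{qde},
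$$
s(t)=\pt+q\Big(\frac1t+\frac{\pt}{t^2}\Big)+q^2\Big(\frac1{2t^3}+\frac{\pt}{4t^4}\Big)+o(q^2).
$$

The section of least area is the $(-2)$-curve. Its obstruction space $H^1(\mathcal O(-2))$ has weight one, so it contributes $z\cdot\pt$ to $\mathbf S$. The next class has Chern number $2$. After deforming $E$ to $\CP^1\times\CP^1$ it is the class of a ruling, so it contributes $q\cdot1$. The remaining classes contribute zero for dimension reasons. Thus $\mathbf S=z\cdot\pt+q$, and
$$
\big(s(-z),\mathbf S\big)=q\,(-1+1)+q^2\Big(-\frac1{2z^2}+\frac1{z^2}\Big)+o(q^2)=\frac{q^2}{2!\,z^2}+o(q^2),
$$
in agreement with Theorem \ref{identity}.

\begin{thebibliography}{HwS}

\bibitem[AHN]{AHN} G. Averkov, J. Hofscheier, B. Nill, {\em Generalized flatness constants, spanning lattice polytopes, and the Gromov width of toric manifolds}, Manuscripta Math. 170 (2023).

\bibitem[BC]{BC} N. C. Bonala, S. Cupit-Foutou, {\em A note on the Gromov width of toric manifolds}, preprint.

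\bibitem[Ca]{Ca} J. Cai, {\em The quartic threefold is symplectically irrational}, arXiv:2605.29143.

\bibitem[CL]{CL} B. Chen, A.-M. Li, {\em Symplectic virtual localization of Gromov-Witten invariants}, arXiv:math/0610370.

\bibitem[Ch]{Ch} Z. Chen, {\em On the exponential type conjecture}, preprint (2024).

\bibitem[Gi]{Gi} A. Givental, {\em Equivariant Gromov-Witten invariants}, Internat. Math. Res. Notices (1996), 613--663.

\bibitem[GP]{GP} T. Graber, R. Pandharipande, {\em Localization of virtual classes}, Invent. Math. 135 (1999), 487--518.

\bibitem[Gr]{Gr} M. Gromov, {\em Pseudo holomorphic curves in symplectic manifolds}, Invent. Math. 82 (1985), 307--347.

\bibitem[Hi]{Hi} A. Hirschi, {\em Properties of Gromov-Witten invariants defined via global Kuranishi charts}, arXiv:2312.03625.

\bibitem[HS]{HS} A. Hirschi, M. Swaminathan, {\em Global Kuranishi charts and a product formula in symplectic Gromov-Witten theory}, arXiv:2212.11797.

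\bibitem[HLR]{HLR} J. Hu, T.-J. Li, Y. Ruan, {\em Birational cobordism invariance of uniruled symplectic manifolds}, Invent. Math. 172 (2008), 231--275.

\bibitem[HwS]{HwS} T. Hwang, D. Y. Suh, {\em Symplectic capacities from Hamiltonian circle actions}, J. Symplectic Geom. 15 (2017).

\bibitem[I]{I} H. Iritani, {\em Shift operators and toric mirror theorem}, Geom. Topol. 21 (2017), 315--343.

\bibitem[Ki]{Ki} F. Kirwan, {\em Cohomology of quotients in symplectic and algebraic geometry}, Princeton University Press, 1984.

\bibitem[LR]{LR} T.-J. Li, Y. Ruan, {\em Symplectic birational geometry}, arXiv:0906.3265.

\bibitem[M]{M} D. McDuff, {\em Hamiltonian $S^1$-manifolds are uniruled}, Duke Math. J. 146 (2009), 449--507.

\bibitem[MT]{MT} D. McDuff, S. Tolman, {\em Topological properties of Hamiltonian circle actions}, arXiv:math/0404338.

\bibitem[PS]{PS} D. Pomerleano, P. Seidel, {\em The quantum connection and the Fourier-Laplace transform}, preprint (2023).

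\bibitem[S]{S} P. Seidel, {\em $\pi_1$ of symplectic automorphism groups and invertibles in quantum homology rings}, Geom. Funct. Anal. 7 (1997), 1046--1095.

\end{thebibliography}

\end{document}
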